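\documentclass[11pt]{article}
\usepackage{enumerate}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\ui}{\mathcal{S}}
\newcommand{\Id}{\hookrightarrow}
\newcommand{\fp}{\operatorname{fp}}
\newcommand{\re}{\operatorname{Re}}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theo}{Theorem}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}
\begin{document}
\title{\bf Complex Interpolation Does Not Preserve Compactness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct two couples of separable Banach spaces with compact embeddings
$E_0\Id F_0$ and $E_1\Id F_1$ such that none of the embeddings
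$[E_0,E_1]_\theta\Id[F_0,F_1]_\theta$, $0<\theta<1$, is compact. This gives a
negative answer to a question which goes back to Calder\'on's paper of 1964.
More precisely, we characterize the sequences of finite-dimensional operators
which factor uniformly through an interpolated compact operator. Applications
concern $s$-numbers, entropy numbers, $(r,2)$-summing norms, and identities
between Minkowski spaces and between Schatten classes.
\end{abstract}

In \cite{kras} Krasnosel'ski\u\i\ added compactness to the Riesz--Thorin
theorem, and in \cite{calderon} Calder\'on obtained a corresponding result for
his complex method under an approximation hypothesis on the spaces. The general
question was left open: If $T$ acts between two interpolation couples and
$T:E_0\to F_0$ is compact, is
\begin{equation}\label{question}
T:[E_0,E_1]_\theta\longrightarrow[F_0,F_1]_\theta,\qquad 0<\theta<1,
\end{equation}
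compact?
\\[10pt]
For the real method the answer is affirmative, by Cwikel \cite{cwikel} and
Cobos, K\"uhn and Schonbek \cite{cks}. For the complex method, Cwikel and Kalton
\cite{ck} proved compactness of \eqref{question} in a number of cases, for
example if $E_0$ is a UMD space, or if $E_0$ is reflexive and of the form
$[W,E_1]_\alpha$. Cwikel, Krugljak and Masty\l o \cite{ckm} reduced the problem
to couples built from spaces of Fourier coefficients, and Cwikel and Janson
\cite{cj} settled the case of the range couple $(FL^\infty,FL^\infty_1)$. To our
knowledge the general problem has remained open, even if $T:E_1\to F_1$ is
compact as well.
\\[5pt]
The question has a quantitative side. Defant and Michels \cite{dm} derived the
Bennett--Carl inequalities and their analogues for Schatten classes by
interpolating summing and mixing norms of a fixed operator in domain and range
simultaneously, and they applied this to Weyl numbers. Their interpolation
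inequality contains a constant $d_\theta[E_0,E_1]$, which they control by
geometric properties of the domain couple. One would like to know how much of
the smallness of an operator survives when nothing is assumed about the spaces.
\\[10pt]
We answer both questions. The operator \eqref{question} need not be compact,
even if $T$ is compact at both ends: the identities of all the spaces $\ell_2^n$
may factor through it uniformly. What does survive is that the function
$\langle Tx,y\rangle$ on the product of the unit balls can be approximated
uniformly by inner products of bounded Hilbert space valued maps.
Theorem~\ref{main} shows that this is the only restriction on the
finite-dimensional parts of \eqref{question}.
\par
The construction has two independent ingredients. In section~3 a large matrix is
compressed by repeated random halving, and each halving is made analytic by a
small correction. In section~4 infinitely many such compressions are joined
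without loss of compactness. For this we use a hierarchy of records, each of
which contains fingerprints of the next finer one. Section~5 turns the resulting
kernel into a pair of couples.

\section{\sc Preliminaries}
All Banach spaces are complex. The closed unit ball of $E$ is $B_E$, and $E'$ is
the dual. A sequence of operators $u_n:X_n\to Y_n$ {\em factors uniformly}
through an operator $T$ if $u_n=Q_nTR_n$ with
$\sup_n\norm{Q_n}\,\norm{R_n}<\infty$.
\par
Our reference for complex interpolation is \cite{BL}. For an interpolation couple
$[E_0,E_1]$ let $\FF[E_0,E_1]$ be Calder\'on's space of analytic functions on
the strip $0\le\re z\le1$, normed by $\max_{j=0,1}\sup_t\norm{f(j+it)}_{E_j}$.
The space $E_\theta=[E_0,E_1]_\theta$ consists of the values $f(\theta)$ and
carries the quotient norm. If $T$ acts between two couples, then $T_0$, $T_1$
and $T_\theta$ denote the induced operators.
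\par
A {\em kernel} is a bounded complex function on a product $X\times Y$ of two
sets. It has {\em finite rank} if it is a finite sum of products $a(x)b(y)$ of
bounded functions; equivalently, its rows span a finite-dimensional space. It is
{\em compact} if it is a uniform limit of kernels of finite rank. The compact
kernels form a closed algebra, and they remain compact when each variable is
replaced by a function of a new variable. The rows of a compact kernel form a
relatively compact subset of $\ell_\infty(Y)$. If $X$ and $Y$ are countable
disjoint unions of tori, all functions are to be measurable, and null sets are
disregarded unless the contrary is stated.
\par
A kernel is {\em Hilbertian} if it has the form $(a(x)\,|\,b(y))$, where $a$ and
$b$ are bounded maps into a Hilbert space. Uniform limits of such kernels are
called {\em almost Hilbertian}; they form a closed linear space. We call an
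operator $u:X\to Y$ almost Hilbertian if the kernel $\langle ux,y\rangle$ on
$B_X\times B_{Y'}$ is. The maps $a$ and $b$ need not be linear. A sequence
$(u_n)$ is almost Hilbertian if this holds for the kernel
\begin{equation}\label{block}
M(x,y)=\begin{cases}\langle u_nx,y\rangle& n=m,\\ 0&n\ne m,\end{cases}
\qquad x\in B_{X_n},\ y\in B_{Y_m'},
\end{equation}
on the disjoint unions of the balls. Since different $n$ can be given orthogonal
Hilbert spaces, this just means that for each accuracy the bounds for $a$ and
$b$ are independent of $n$. Approximation of this kind underlies Pisier's
characterization of uniformly curved spaces \cite[9.2]{pisier}.
\par
A {\em torus} is a finite power $\T^d$ of the unit circle, with normalized Haar
measure and a fixed order of its coordinates. For $\alpha\in\Z^d$ we write
$\alpha>0$ if the last non-zero entry of $\alpha$ is positive. A function on
$\T^d$ is {\em analytic} if its Fourier spectrum lies in $\{\alpha\ge0\}$. The
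bounded analytic functions form an algebra on which the mean is multiplicative,
and $H_0^\infty(\T^d)$ denotes those of mean zero. If $h\in H_0^\infty$ is a
function of a block of consecutive coordinates, and $c$ is any bounded function
of the coordinates before this block, then $ch\in H_0^\infty$.
\par
For $\zeta=e^{2\pi it}$, $0\le t<1$, let $[\zeta]_b$ be the word of the first
$b$ binary digits of $t$; we call them the digits of $\zeta$. This word
specifies the dyadic arc of generation $b$ which contains $\zeta$. Put
$\sigma(\zeta)=1$ if $[\zeta]_1=0$, and $\sigma(\zeta)=-1$ otherwise.

\section{\sc Complex Interpolation of Compact Operators}
The main result describes the finite-dimensional parts of interpolated compact
operators.
\begin{theo}\label{main}
For a sequence of operators $u_n:X_n\to Y_n$ between finite-dimensional Banach
spaces the following are equivalent:
\begin{enumerate}[\rm(1)]
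\item There are $0<\theta<1$ and an operator $T$ between two interpolation
couples such that $T_0$ is compact and $(u_n)$ factors uniformly through
$T_\theta$.
\item The sequence $(u_n)$ is almost Hilbertian.
\item There are couples $[E_0,E_1]$ and $[F_0,F_1]$ of separable Banach spaces,
with compact embeddings $E_0\Id F_0$ and $E_1\Id F_1$, such that for every
$0<\theta<1$ the sequence $(u_n)$ factors uniformly through
$E_\theta\Id F_\theta$.
\end{enumerate}
\end{theo}
The identities of the spaces $\ell_2^n$ satisfy (2). They do not factor
uniformly through a compact operator, since the image of the unit ball would
then contain arbitrarily large sets with a fixed separation. Hence:
\begin{cor}\label{calderon}
There are couples $[E_0,E_1]$ and $[F_0,F_1]$ of separable Banach spaces such
that $E_0\Id F_0$ and $E_1\Id F_1$ are compact, while for every $0<\theta<1$ the
identities of the spaces $\ell_2^n$ factor uniformly through
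$E_\theta\Id F_\theta$. In particular, this embedding is not compact.
\end{cor}
The implication $(3)\Rightarrow(1)$ is trivial, and $(2)\Rightarrow(3)$ occupies
sections 3--5. The implication $(1)\Rightarrow(2)$ follows from the next lemma,
because under (1) the kernel of each $u_n$ arises by substitution from a fixed
multiple of the kernel of $T_\theta$. The Hilbert space case of the lemma is
essentially known from \cite{pisier} and will be used only in section~6.
\begin{lemma}\label{necessary}
Let $T$ act from $[E_0,E_1]$ to $[F_0,F_1]$, and let $0<\theta<1$. If $T_0$ is
compact, or if $E_0$ is a Hilbert space, then $T_\theta$ is almost Hilbertian.
\end{lemma}
\begin{proof}
Assume $\norm{T_0},\norm{T_1}\le1$. By \cite[4.2.2]{BL} we may assume that in
both couples the intersection is dense in the two spaces. It suffices to
approximate $\langle Tx,y\rangle$ for $x$ and $y$ in dense subsets of the unit
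balls. So by \cite[4.2.3]{BL} let $x=f_x(\theta)$, where
$f_x\in\FF[E_0,E_1]$ has norm less than $1$ and takes its values in a
finite-dimensional subspace of $E_0\cap E_1$.

Let $\norm{y}_{F_\theta'}<1$. The duality theorem
$F_\theta'=[F_0',F_1']^\theta$ \cite[4.5.1]{BL} gives an analytic function $g_y$
on the open strip, with values in $(F_0\cap F_1)'$, such that $g_y(\theta)=y$
and the following holds. For $b\in F_0\cap F_1$ the function
$\langle b,g_y\rangle$ is bounded, and its boundary values on $\re z=j$ have
modulus at most $\norm{b}_{F_j}$. On any finite-dimensional subspace of
$F_0\cap F_1$ these boundary values define, for almost all $t$, a functional
$g_y(j+it)$ of norm at most $1$ with respect to $F_j$.

Apply the Poisson formula at $\theta$ to
$e^{N(\theta-z)}\langle Tf_x(z),g_y(z)\rangle$. If $\mu$ is the part of harmonic
measure on $\re z=0$, then $\langle Tx,y\rangle$ differs by at most
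$e^{-N(1-\theta)}$ from
\begin{equation}\label{carleman}
\int e^{N(\theta-it)}\langle Tf_x(it),g_y(it)\rangle\,d\mu(t).
\end{equation}
It remains to show that \eqref{carleman} is almost Hilbertian for fixed $N$.
The integral is linear in $f_x$ and has modulus at most
$e^{N\theta}\norm{f_x}_{L_2(\mu;E_0)}$. If $E_0$ is a Hilbert space, it is
therefore a Hilbertian kernel.

If $T_0$ is compact, choose a finite $\varepsilon$-net $b_1,\dots,b_k$ of
$T(B_{E_0}\cap E_1)$ in the norm of $F_0$, contained in this set. Partition $\R$
into measurable sets $A_{x,1},\dots,A_{x,k}$ such that
$\norm{Tf_x(it)-b_l}_{F_0}\le\varepsilon$ on $A_{x,l}$. Up to an error
$\varepsilon e^{N\theta}$, \eqref{carleman} equals
$$\sum_{l=1}^k\int 1_{A_{x,l}}(t)\cdot
e^{N(\theta-it)}\langle b_l,g_y(it)\rangle\,d\mu(t),$$
which is a Hilbertian kernel with Hilbert space $L_2(\mu;\ell_2^k)$.
\end{proof}

\section{\sc Analytic Kernels with a Prescribed Mean}
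In this section the finite parts of an almost Hilbertian kernel are obtained as
means of analytic functions, all taken from one compact kernel. Two lemmas
prepare this. The first one does not yet involve analyticity.
\begin{lemma}\label{average}
Let $M$ be an almost Hilbertian kernel on $X\times Y$. There are a compact metric
space $K$, a continuous function $\kappa$ on $K\times K$, and $K$-valued random
variables $a_x$, $b_y$ on a common probability space such that
$$M(x,y)=\EE\,\kappa(a_x,b_y),\qquad x\in X,\ y\in Y.$$
\end{lemma}
\begin{proof}
Let $|M|\le\eta$, where $\eta>0$. Approximate $M$ by a Hilbertian kernel, realize
the Hilbert space by Gaussian variables, and truncate these at a large level $C$.
This gives random variables $a'_x$, $b'_y$ of modulus at most $C$ with
$|M(x,y)-\EE\,a'_xb'_y|\le\eta/4$ for all $x,y$. Take $d$ independent copies of
the whole family, and let $a^{(1)}_x,b^{(1)}_y\in K_1:=\{|z|\le C\}^d$ be the
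resulting vectors. Put
$$\kappa_1(a,b):=\pi\Bigl(\frac1d\sum_{i=1}^da_ib_i\Bigr),$$
where $\pi$ is the nearest point map onto $\{|z|\le\eta\}$. Since $\pi$ is
$1$-Lipschitz and fixes $M(x,y)$, for large $d$
$$|M(x,y)-\EE\,\kappa_1(a_x^{(1)},b_y^{(1)})|\le\eta/4+C^2d^{-1/2}\le\eta/2.$$
By the Stone--Weierstrass theorem $\kappa_1$ is a uniform limit of sums of
products of continuous functions of one variable. Hence the kernel
$\EE\,\kappa_1(a_x^{(1)},b_y^{(1)})$ is almost Hilbertian, and so is its
difference from $M$. Repeat the argument with this difference and $\eta/2$, and
so on. We obtain functions $\kappa_i$ on $K_i\times K_i$ with
$|\kappa_i|\le2^{1-i}\eta$. Take $K=\prod_iK_i$, $\kappa=\sum_i\kappa_i$, and the
product of the probability spaces.
\end{proof}
The second lemma is the dual form of a known inequality for Hardy martingales
(see \cite{bourgain} and \cite{hp}); we include the argument. For $c\in\C^d$ put
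$$\Delta_c(\xi):=\sum_{i=1}^dc_i\,\sigma(\xi_i),\qquad\xi\in\T^d.$$
\begin{lemma}\label{correction}
There is a continuous map $\gamma_d:\C^d\to L_\infty(\T^d)$ such that
$$\norm{\gamma_d(c)}_\infty\le4\norm{c}_2\qquad\text{and}\qquad
\Delta_c-\gamma_d(c)\in H_0^\infty(\T^d).$$
\end{lemma}
\begin{proof}
Let $h\in H^1(\T)$ have norm $1$, and write $h=h_1h_2$ with $h_1,h_2$ of norm $1$
in $H^2$. Since $|h(0)|\le|h_i(0)|$, we have
$\norm{h_i-h_i(0)}_2^2\le1-|h(0)|^2$. The identity
$h-h(0)=(h_1-h_1(0))h_2+h_1(0)(h_2-h_2(0))$ and homogeneity give
\begin{equation}\label{hone}
|h(0)|^2+\tfrac14\norm{h-h(0)}_1^2\le\norm{h}_1^2,\qquad h\in H^1(\T).
\end{equation}
Now let $f$ be an analytic trigonometric polynomial on $\T^d$, and let $f_i$ be
its conditional expectation given $\xi_1,\dots,\xi_i$. As a function of $\xi_i$,
$f_i$ is an analytic polynomial with constant term $f_{i-1}$. By \eqref{hone} and
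Minkowski's inequality,
$\norm{f_{i-1}}_1^2+\frac14\norm{f_i-f_{i-1}}_1^2\le\norm{f_i}_1^2$. Therefore
$$\Bigl|\int\Delta_cf\Bigr|
=\Bigl|\sum_ic_i\int\sigma(\xi_i)(f_i-f_{i-1})\Bigr|
\le\sum_i|c_i|\,\norm{f_i-f_{i-1}}_1\le2\norm{c}_2\norm{f}_1.$$
The annihilator of these $f$ in $L_\infty$ is $H_0^\infty$. So by the
Hahn--Banach theorem the class of $\Delta_c$ in $L_\infty/H_0^\infty$ has norm at
most $2\norm{c}_2$. By the Bartle--Graves theorem in the form
\cite[7.2]{michael}, every quotient map of Banach spaces has a continuous right
inverse which increases norms by a factor of at most $2$. Apply such an inverse
to the class of $\Delta_c$.
\end{proof}

\begin{lemma}\label{halving}
Let $M$ be an almost Hilbertian kernel on $X\times Y$, and let $(I_n)$ and $(J_n)$
be sequences of pairwise disjoint finite subsets of $X$ and $Y$, respectively.
There are tori $\Xi_n$ and a compact kernel $\Psi_{xy}(\xi,\xi')$ on
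$$\bigsqcup_n(I_n\times\Xi_n)\ \times\ \bigsqcup_m(J_m\times\Xi_m)$$
with the following properties:
\begin{enumerate}[\rm(a)]
\item It depends on $\xi'$ only through the first digit of each coordinate.
\item For $x\in I_n$ and $y\in J_n$ the function
$\psi_{xy}(\xi):=\Psi_{xy}(\xi,\xi)$ is analytic on $\Xi_n$, and its mean differs
from $M(x,y)$ by at most $1/n$.
\end{enumerate}
\end{lemma}
Because of (a), the function $\psi_{xy}$ is well defined almost everywhere.
\begin{proof}
Take $K$ and $\kappa$ from lemma~\ref{average}, and for $a,b\in K^{2^j}$ put
$$A_j(a,b):=2^{-j}\sum_{i=1}^{2^j}\kappa(a_i,b_i).$$
By the law of large numbers there are, for each $n$, an integer $q=q_n\ge1$ and
vectors $a^q(x),b^q(y)\in K^{2^q}$ such that
\begin{equation}\label{sample}
|A_q(a^q(x),b^q(y))-M(x,y)|\le1/n,\qquad x\in I_n,\ y\in J_n.
\end{equation}
Let $\Xi_n$ consist of the points $\xi=(\xi^{q-1},\dots,\xi^1,\xi^0)$ with
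$\xi^j\in\T^{2^j}$, the blocks being ordered as written. For $j=q-1,\dots,0$
define $a^j=a^j(x,\xi)\in K^{2^j}$ by keeping one entry of each pair:
$$a^j_i:=\begin{cases}a^{j+1}_{2i-1}&\text{if }\sigma(\xi^j_i)=1,\\
a^{j+1}_{2i}&\text{if }\sigma(\xi^j_i)=-1.\end{cases}$$
Define $b^j(y,\xi)$ in the same way. For $a,b\in K^{2^{j+1}}$ let
$c^j(a,b)\in\C^{2^j}$ have the entries
$$2^{-j-1}\bigl(\k\kappa(a_{2i-1},b_{2i-1})-\kappa(a_{2i},b_{2i})\bigr).$$
Then $\norm{c^j(a,b)}_2\le2^{-j/2}\norm{\kappa}_\infty$. If the same $\xi$ is used
for $x$ and $y$, then
\begin{equation}\label{step}
A_j(a^j,b^j)-A_{j+1}(a^{j+1},b^{j+1})=\Delta_{c^j(a^{j+1},b^{j+1})}(\xi^j).
\end{equation}
For $x\in I_n$ and $y\in J_m$, with $a^j=a^j(x,\xi)$ and $b^j=b^j(y,\xi')$, put
$$\Psi_{xy}(\xi,\xi'):=\kappa(a^0,b^0)
-\sum_{0\le j<\min(q_n,q_m)}\gamma_{2^j}\bigl(c^j(a^{j+1},b^{j+1})\bigr)(\xi^j).$$
Property (a) is clear. The map $(a,b)\mapsto\gamma_{2^j}(c^j(a,b))$ is continuous
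from a product of two compact spaces into $L_\infty(\T^{2^j})$, and it does not
depend on $n$ or $m$. So it is a uniform limit of finite sums of terms
$\phi(a)\phi'(b)h$ with continuous $\phi,\phi'$ and $h\in L_\infty(\T^{2^j})$.
Consequently the $j$-th summand, extended by zero where $q_n\le j$ or $q_m\le j$,
is a compact kernel. Its norm is at most $4\cdot2^{-j/2}\norm{\kappa}_\infty$. The
first term is compact for the same reason, and thus $\Psi$ is compact.

Finally, let $n=m$ and $\xi=\xi'$. By \eqref{step},
$$\psi_{xy}(\xi)=A_q(a^q(x),b^q(y))
+\sum_{0\le j<q}\bigl(\Delta_{c^j}-\gamma_{2^j}(c^j)\bigr)(\xi^j).$$
Here $c^j=c^j(a^{j+1},b^{j+1})$ takes finitely many values and depends only on the
blocks before $\xi^j$. Hence every summand lies in $H_0^\infty(\Xi_n)$, and (b)
follows from \eqref{sample}.
\end{proof}

\section{\sc Localization to the Diagonal}
Lemma~\ref{halving} gives analyticity only for $n=m$ and $\xi=\xi'$. We now
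construct a compact kernel which cuts off everything else, up to a term that is
analytic in each of the two variables.
\par
Put $D_k:=\{0,2^{-k},\dots,1-2^{-k}\}$; we think of its elements as times. Given
tori $\Xi_n$, choose integers $1\le k_1<k_2<\dots$ with $\dim\Xi_n\le2^{k_n}$, and
let
$$\Omega_n:=\Xi_n\times\T^{D_{k_n}},\qquad\Omega:=\bigsqcup_n\Omega_n.$$
The points of $\Omega_n$ are written $\omega=(\xi,(\zeta_t)_{t\in D_{k_n}})$. The
coordinates of $\xi$ come first, followed by the $\zeta_t$ in the order of time.
\begin{theo}\label{local}
There are kernels $\tau$ and $S$ on $\Omega\times\Omega$ with the following
properties:
\begin{enumerate}[\rm(a)]
\item The kernel $\tau+S$ is compact.
\item On each $\Omega_n\times\Omega_m$ the kernel $S$ is a finite sum of terms
$c(\omega)c'(\omega')(\zeta_t\zeta_t')^l$, where $l\ge1$, and $c$ and $c'$ are
bounded functions of the coordinates before $\zeta_t$ and $\zeta_t'$,
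respectively.
\item $0\le\tau\le1$. If $\tau(\omega,\omega')\ne0$, then $\omega$ and $\omega'$
lie in the same $\Omega_n$, and corresponding coordinates of $\xi$ and $\xi'$ have
the same first digit.
\item On each $\Omega_n$ there are an analytic function $O_n$ with $|O_n|\le1$ and
mean $o_n\ge1/2$, and a function $U_n$ with $0\le U_n\le1$,
$U_n(\omega^{-1})=U_n(\omega)$ and $U_n=1$ near the identity, such that
$$|O_n(\omega)|\cdot|\tau(\omega,\omega')-U_n(\omega/\omega')|\le2^{-n},
\qquad\omega,\omega'\in\Omega_n.$$
\end{enumerate}
\end{theo}
The proof is based on a lemma which shortens a word of $r^2$ binary digits to
about $jr$ digits. Different words may then collide, but every collision forces a
certain analytic monomial to be close to $1$. Put
$$r_j:=4^{j+3},\qquad\Sigma_j:=\{1,\dots,2^{r_j}\}^{r_j},\qquad j\ge1.$$
\begin{lemma}\label{finger}
To $s\in\Sigma_j$ and $\zeta\in\T$ one can assign a binary word $\fp_j(s,\zeta)$
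of length $(j+1)(r_j+1)$, depending only on $s$ and $[\zeta]_{2r_j}$, with the
following property. For $s\ne s'$ there is an integer $l=l(s,s')\ge1$ such that
for all $\zeta,\zeta'\in\T$
$$\fp_j(s,\zeta)=\fp_j(s',\zeta')\quad\Longrightarrow\quad
|(\zeta\zeta')^l-1|\le4\pi\,2^{-j}.$$
\end{lemma}
\begin{proof}
Write $r=r_j$, let $z$ be the initial point of the dyadic arc of generation
$r+j+1$ containing $\zeta$, and put
$$\fp_j(s,\zeta):=\bigl([\zeta]_{r+j+1},[z^{2s_1}]_j,\dots,[z^{2s_r}]_j\bigr).$$
For $s\ne s'$ choose $i$ with $s_i\ne s_i'$, and let $l:=|s_i-s_i'|<2^r$. If the
two words agree, then $\zeta$ and $\zeta'$ give the same $z$, and $z^{2s_i}$ and
$z^{2s_i'}$ lie in the same arc of generation $j$. Thus
$|z^{2l}-1|\le2\pi2^{-j}$, and
$|(\zeta\zeta')^l-z^{2l}|\le2l\cdot2\pi2^{-(r+j+1)}\le2\pi2^{-j}$.
\end{proof}
Equality testing by fingerprints is a standard device (see \cite{kr}). The
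telescoping series in the following proof is suggested by the solutions of the
approximation problem by Enflo \cite{enflo} and Davie \cite{davie}, and the
dependence of each level on a finer one by Vershik's non-standard filtrations
\cite{vershik}. No result from these papers is needed.

\begin{proof}[Proof of theorem~\ref{local}]
i) {\em The records.} We attach to each $\omega\in\Omega_n$, each level $j\ge1$
and each time $0\le t\le1$ a record $\rho_j(t)=\rho_j(t,\omega)$. Write $k=k_n$.
\par
For $j>k$ it is the {\em full record} at time $t$. This consists of the label $n$
and the first $2r_k(\lceil2^kt\rceil+1)$ digits of every coordinate of $\xi$ and
of every $\zeta_{t'}$ with $t'<t$.
\par
For $j\le k$ it is a {\em short record}, namely the list
$$\rho_j(t):=\bigl(w_{i,t'}\,:\,1\le i\le j,\ t'\in D_i,\ t'<t\bigr),$$
where $w_{i,t'}$ is a binary word of length $(i+1)(r_i+1)$, to be specified in a
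moment. A short record carries no label and is never regarded as equal to a full
one.
\par
Fix $j$ and $t\in D_j$, and consider all $n$ with $k_n\ge j$. If $k_n>j$, then
$\rho_{j+1}(t)$ is a short record. Its number of digits is independent of $n$ and
at most
$$\sum_{i=1}^{j+1}2^i(i+1)(r_i+1)\le2^{j+5}(j+2)\,r_j<r_j^2.$$
There is at most one $n$ with $k_n=j$. For this $n$ the record is full, and its
number of digits is at most
$$2^{j+1}\cdot2r_j(2^j+1)\le2^{2j+3}r_j<r_j^2.$$
Since $|\Sigma_j|=2^{r_j^2}$, there is an injection $\iota_{j,t}$ into $\Sigma_j$
from the set of all formally possible records of these two kinds. It is the same
for all $n$. Now define
\begin{equation}\label{recursion}
s_{j,t}:=\iota_{j,t}(\rho_{j+1}(t)),\qquad w_{j,t}:=\fp_j(s_{j,t},\zeta_t),
\qquad j\le k,\ t\in D_j.
\end{equation}
This is a recursion over the finitely many times in $D_k$, because
$\rho_{j+1}(t)$ involves only words from times before $t$.
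\par
We note three facts. First, $\rho_j(t)$ depends only on $\xi$ and the $\zeta_{t'}$
with $t'<t$. Second, $\rho_j(t)$ determines $\rho_i(t')$ for $i\le j$ and
$t'\le t$. For a short record this is obvious. A full record determines the
earlier full records and the words $[\zeta_{t'}]_{2r_k}$, $t'<t$; by
\eqref{recursion} and induction on time it then determines all $w_{i,t'}$ with
$t'<t$. Third, for fixed $j$ and $t$ the record $\rho_j(t)$ takes only finitely
many values on the whole of $\Omega$, since only finitely many $n$ satisfy
$k_n<j$.
\\[5pt]
ii) {\em The kernels.} For $\omega\in\Omega_n$ and $\omega'\in\Omega_m$ put
$$e_j(t):=\begin{cases}1&\text{if }\rho_j(t,\omega)=\rho_j(t,\omega'),\\
0&\text{otherwise,}\end{cases}\qquad\quad\tau_j:=\int_0^1e_j(t)\,dt.$$
By the second fact, $e_j(t)$ is non-increasing in $j$ and in $t$. The kernel
$\tau_j$ is a function of $\rho_j(1,\omega)$ and $\rho_j(1,\omega')$, so it has
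finite rank. For $j>\min(k_n,k_m)$ the function $e_j$ does not depend on $j$, and
it vanishes if $n\ne m$. Hence $\tau:=\lim_j\tau_j$ exists pointwise. It is
defined by the agreement of full records, and so it satisfies (c).
\par
For $j\le\min(k_n,k_m)$ define
$$S_j:=2^{-j}\sum_{t\in D_j}\bigl(e_j(t)-e_{j+1}(t)\bigr)\,
(\zeta_t\zeta_t')^{\,l(s_{j,t},s'_{j,t})},$$
where primes refer to $\omega'$, and put $S_j:=0$ for larger $j$. The exponent is
needed only when $e_{j+1}(t)=0$, and in this case $s_{j,t}\ne s'_{j,t}$. Split the
$t$-th summand according to the finitely many values of $\rho_{j+1}(t,\omega)$ and
$\rho_{j+1}(t,\omega')$. This shows that $S_j$ has finite rank on
$\Omega\times\Omega$, and that $S:=\sum_jS_j$ has the form required in (b).
\\[5pt]
iii) {\em Compactness.} We claim that on all of $\Omega\times\Omega$
\begin{equation}\label{key}
|S_j-(\tau_j-\tau_{j+1})|\le16\cdot2^{-j}.
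\end{equation}
For $j>\min(k_n,k_m)$ the left side vanishes. Otherwise consider a time $t\in D_j$
with $e_j(t)-e_{j+1}(t)=1$. If also $e_j(t+2^{-j})=1$, then $w_{j,t}=w'_{j,t}$,
and by lemma~\ref{finger} the monomial in the $t$-th summand is within
$4\pi2^{-j}$ of $1$. By monotonicity there is at most one $t\in D_j$ with
$e_j(t)=1$ and $e_j(t+2^{-j})=0$. Therefore
$$\Bigl|S_j-2^{-j}\sum_{t\in D_j}\bigl(e_j(t)-e_{j+1}(t)\bigr)\Bigr|
\le(4\pi+2)\,2^{-j}.$$
The Riemann sums $2^{-j}\sum_{t\in D_j}e_i(t)$, $i=j,j+1$, exceed $\tau_i$ by
numbers in $[0,2^{-j}]$. Since $4\pi+3<16$, this proves \eqref{key}. It follows
that
$$\tau+S=\tau_1+\sum_{j\ge1}(S_j-\tau_j+\tau_{j+1})$$
is a uniformly convergent series of kernels of finite rank. In particular $S$ is
bounded, and (a) holds.
\\[5pt]
iv) {\em Approximate translation invariance.} Fix $n$, and write $k=k_n$, $L=2^k$
and $b_l=2r_k(l+1)$. Measure distances on $\T$ by normalized arc length. For
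$1\le l\le L$ let $\chi_l(\omega)=1$ if all coordinates of $\xi$ and all $\zeta_t$
with $t<l/L$ have distance less than $2^{-b_l}$ from $1$, and let
$\chi_l(\omega)=0$ otherwise. Put $U_n:=L^{-1}\sum_{l=1}^L\chi_l$. On
$\Omega_n\times\Omega_n$ we have
$$\tau=L^{-1}\sum_{l=1}^Le_{k+1}(l/L)\qquad\text{and}\qquad
e_{k+1}(l/L)\le\chi_l(\omega/\omega').$$
Let $N\subset\T$ be the set of points which, for some $1\le l<L$, lie within
$2^{-b_{l+1}}$ of an endpoint of a dyadic arc of generation $b_l$. Its measure
satisfies $|N|\le2L\cdot2^{-2r_k}$. If no coordinate of $\omega$ lies in $N$, then
$\chi_{l+1}(\omega/\omega')\le e_{k+1}(l/L)$ for $1\le l<L$, and hence
$$0\le U_n(\omega/\omega')-\tau(\omega,\omega')\le1/L.$$
Let $h$ be the outer function on $\T$ with modulus $1/L$ on $N$, modulus $1$
elsewhere, and $h(0)>0$. Let $O_n(\omega)$ be the product of the values of $h$ at
the coordinates of $\omega$. There are at most $2L$ coordinates, so the mean of
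$O_n$ is at least $L^{-2L|N|}\ge1/2$, because $4kL^2\le2^{2r_k}$. Moreover
$|O_n(\omega)|\le1/L$ if some coordinate of $\omega$ lies in $N$. Since
$1/L\le2^{-n}$, this gives (d).
\end{proof}

\section{\sc Construction of the Couples}
Let $(u_n)$ be almost Hilbertian. Choose finite $1/2$-nets $I_n$ of $B_{X_n}$ and
$J_n$ of $B_{Y_n'}$, contained in these balls, and regard the nets for different
$n$ as disjoint. In this section $x\in I_n$ and $y\in J_m$ unless something else
is said, and $M$ is the kernel \eqref{block}. Apply lemma~\ref{halving} to these
data, and theorem~\ref{local} to the resulting tori $\Xi_n$. The next lemma
combines the two results. Its statements hold at every point, without exceptional
null sets.
\begin{lemma}\label{kernel}
There are finite symmetric sets $\Gamma_n\ni0$ of frequencies on $\Omega_n$,
trigonometric polynomials $v_n$ with spectrum in $\Gamma_n$, and uniformly bounded
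trigonometric polynomials $P_{xy}$ on $\Omega_n\times\Omega_m$ with spectrum in
$\Gamma_n\times\Gamma_m$, such that:
\begin{enumerate}[\rm(a)]
\item $0\le v_n\le1$, $v_n(\omega^{-1})=v_n(\omega)$ and $v_n(1)\ge1/4$.
\item Let $\widehat P_{xy}(\alpha,\alpha')\ne0$. If $n\ne m$, then $\alpha>0$ and
$\alpha'>0$. If $n=m$, then $\alpha+\alpha'>0$.
\item The kernel
$$\Phi_{xy}(\omega,\omega'):=M(x,y)\,v_n(\omega/\omega')+P_{xy}(\omega,\omega')$$
in the variables $(x,\omega)$ and $(y,\omega')$ is compact. Here the first term is
zero for $n\ne m$.
\end{enumerate}
\end{lemma}
\begin{proof}
The kernel
$$\Lambda:=O_n(\omega)\,\Psi_{xy}(\xi,\xi')\,(\tau+S)(\omega,\omega')$$
is a product of compact kernels and therefore compact. By
theorem~\ref{local}\,(b), its part $O_n\Psi_{xy}S$ has spectrum in
$\{\alpha>0,\ \alpha'>0\}$. By theorem~\ref{local}\,(c) and
lemma~\ref{halving}\,(a), the remaining part is zero for $n\ne m$ and equals
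$O_n(\omega)\psi_{xy}(\xi)\tau(\omega,\omega')$ for $n=m$.
\par
For $n=m$ replace this remaining part by
\begin{equation}\label{replace}
O_n(\omega)\Bigl(\psi_{xy}(\xi)-\int\psi_{xy}+M(x,y)\Bigr)U_n(\omega/\omega'),
\end{equation}
and call the new kernel $\Lambda'$. The difference $\Lambda'-\Lambda$ vanishes for
$n\ne m$, and for $n=m$ it is at most $2^{-n}\norm{\Psi}_\infty+1/n$ in modulus.
The product of the first two factors in \eqref{replace} is analytic with mean
$o_nM(x,y)$. So \eqref{replace} is the sum of $o_nM(x,y)U_n(\omega/\omega')$ and a
function with spectrum in $\{\alpha+\alpha'>0\}$.
\par
Choose a product $\varphi_n$ of Fej\'er kernels on $\Omega_n$ with
$(U_n*\varphi_n*\varphi_n)(1)\ge1/2$. Let $\Gamma_n$ be its spectrum, and put
$v_n:=o_n\,U_n*\varphi_n*\varphi_n$. Let $\Phi$ be obtained from $\Lambda'$ by
convolution with $\varphi_n$ in $\omega$ and with $\varphi_m$ in $\omega'$. Then
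$\Phi$ has the stated form, and (a) and (b) hold.
\par
This smoothing preserves finite rank and is a contraction from the essential
supremum norm to the supremum norm. Hence it takes $\Lambda$ to a compact kernel.
It takes $\Lambda'-\Lambda$ to a block diagonal kernel whose blocks have finite
rank and tend to zero uniformly, and such a kernel is compact too. This proves
(c).
\end{proof}

\begin{proof}[Proof of the implication $(2)\Rightarrow(3)$ in theorem~\ref{main}]
i) {\em Passage to the strip.} Choose a real linear form $\lambda_n$ on the
frequencies of $\Omega_n$ such that $\lambda_n(\alpha)\ge4n$ for all
$\alpha\in\Gamma_n+\Gamma_n$ with $\alpha>0$. Any form with sufficiently large and
rapidly increasing coefficients will do. For $z,w\in\C$ put
\begin{align*}
p^0_{xy}(z,w)&:=M(x,y)\sum_\alpha\widehat v_n(\alpha)\,
e^{-\lambda_n(\alpha)(z-w)},\\
p_{xy}(z,w)&:=\sum_{\alpha,\alpha'}\widehat P_{xy}(\alpha,\alpha')\,
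e^{-\lambda_n(\alpha)z-\lambda_m(\alpha')w}.
\end{align*}
For real $s$ the character $\alpha\mapsto e^{-is\lambda_n(\alpha)}$ is a point of
$\Omega_n$. So the kernel
\begin{equation}\label{boundary}
p^0_{xy}(is,it)+p_{xy}(is,it)
\end{equation}
in the variables $(x,s)$ and $(y,t)$ arises from $\Phi$ by substitution and is
compact. Also $|p_{xy}(is,it)|\le C$ with a constant $C$ independent of all
variables. By lemma~\ref{kernel}\,(b), every non-zero term of $p_{xy}$ satisfies
$\lambda_n(\alpha)+\lambda_m(\alpha')\ge2(n+m)$. Hence
$z\mapsto e^{2(n+m)z}p_{xy}(z+is,z+it)$ is bounded in the right half-plane, and
the maximum principle yields
\begin{equation}\label{decay}
|p_{xy}(1+is,1+it)|\le Ce^{-2(n+m)}.
\end{equation}
Since $v_n$ is even, we also have $p^0_{xy}(1-z,1-w)=p^0_{xy}(z,w)$.
\\[5pt]
ii) {\em Two families of analytic functions.} Consider the algebraic direct sums
$$V^0:=\bigoplus_nX_n\otimes\C^{\Gamma_n},\qquad
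V^+=V^-:=\bigoplus_n\C^{I_n\times\Gamma_n},\qquad V:=V^0\oplus V^+\oplus V^-.$$
Define $W=W^0\oplus W^+\oplus W^-$ in the same way with $Y_n'$ and $J_n$. We denote
all unit vectors by $\mathbf e$. Let $\beta$ be the bilinear form on $V\times W$
which pairs only summands with the same superscript, according to
\begin{align*}
\beta(x\otimes\mathbf e_\alpha,y\otimes\mathbf e_{\alpha'})
&:=\begin{cases}\langle u_nx,y\rangle\,\widehat v_n(\alpha)
&\text{if $n=m$ and $\alpha'=-\alpha$,}\\ 0&\text{otherwise}\end{cases}
&&\text{on }V^0\times W^0,\\
\beta(\mathbf e_{x,\alpha},\mathbf e_{y,\alpha'})
&:=\widehat P_{xy}(\alpha,\alpha')&&\text{on }V^\pm\times W^\pm.
\end{align*}
For $x\in I_n$ define functions with values in $V^0$, $V^+$ and $V^-$,
respectively, by
\begin{gather*}
f^0_x(z):=\sum_{\alpha\in\Gamma_n}e^{-\lambda_n(\alpha)z}\,x\otimes\mathbf e_\alpha,\\
f^+_x(z):=\sum_{\alpha\in\Gamma_n}e^{-\lambda_n(\alpha)z}\,\mathbf e_{x,\alpha},\qquad
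f^-_x(z):=\sum_{\alpha\in\Gamma_n}e^{-\lambda_n(\alpha)(1-z)}\,\mathbf e_{x,\alpha}.
\end{gather*}
The first formula makes sense for every $x\in X_n$ and is linear in $x$. Let $\GG$
be the family of all the functions
$$f_x:=f^0_x+f^+_x+f^-_x,\qquad\tilde f^+_x(z):=\frac{e^{nz}}n\,f^+_x(z),\qquad
\tilde f^-_x(z):=\frac{e^{n(1-z)}}n\,f^-_x(z).$$
Define $g^0_y,g^\pm_y$ and the family $\GG'$ of the $W$-valued functions
$g_y,\tilde g^\pm_y$ by the same formulas. Then
$$\beta(f_x(z),g_y(w))=p^0_{xy}(z,w)+p_{xy}(z,w)+p_{xy}(1-z,1-w).$$
We claim that for $j=0,1$ the kernel
\begin{equation}\label{big}
\beta(f(j+is),g(j+it))\qquad\text{on }(\GG\times\R)\times(\GG'\times\R)
\end{equation}
is compact. The reflection $z\mapsto1-z$ merely interchanges the roles of $+$ and
$-$, so it suffices to treat $j=0$. The kernel has nine parts, according to the
types of $f$ and $g$. Subtract the compact kernel \eqref{boundary} from the part
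belonging to $(f_x,g_y)$. By \eqref{decay} and $|p_{xy}(is,it)|\le C$, each of the
nine remaining parts is bounded either by $C/n$ or by $C/m$. In the first case it
is the uniform limit of its restrictions to $n\le n_0$, and these have finite rank
because the functions involved take their values in a finite-dimensional space.
The second case is symmetric. This proves the claim.
\\[5pt]
iii) {\em The spaces.} Let $V_*\subset V$ and $W_*\subset W$ be the linear spans of
all values of the functions in $\GG$ and $\GG'$, respectively. By the identity
theorem, each of them is already spanned by the values on any one vertical line.
Let $Z$ be the algebraic dual of $W_*$ with the topology of pointwise convergence,
and define $J:V_*\to Z$ by $Jv:=\beta(v,\cdot)$. For $j=0,1$ the functionals
$\phi\in Z$ with
$$\norm{\phi}_j:=\sup\{|\phi(g(j+it))|\,:\,g\in\GG',\ t\in\R\}<\infty$$
form a Banach space $Z_j$ which is continuously embedded in $Z$. By the
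compactness of \eqref{big},
$$K_j:=\{Jf(j+is)\,:\,f\in\GG,\ s\in\R\}$$
is a relatively compact subset of $Z_j$, and its linear span is $JV_*$.
\par
Let $F_j$ be the closure of $JV_*$ in $Z_j$. Let $E_j$ be the image of
$\ell_1(K_j)$ in $F_j$ under the summation map, with the quotient norm. Then
$[E_0,E_1]$ and $[F_0,F_1]$ are interpolation couples inside $Z$. All four spaces
are separable, since they contain $JV_*$ densely and this space has countable
dimension. The unit ball of $E_j$ lies in the closed absolutely convex hull of
$K_j$. Thus $E_j\Id F_j$ is compact for $j=0,1$.
\\[5pt]
iv) {\em The factorization.} Fix $0<\theta<1$. For $f\in\GG$ and $\varepsilon>0$
the function $e^{\varepsilon(z-\theta)^2}Jf(z)$ takes its values in a
finite-dimensional subspace of $E_0\cap E_1$. It belongs to $\FF[E_0,E_1]$ and has
norm at most $e^\varepsilon$. For $g\in\GG'$ and $h\in\FF[F_0,F_1]$ the scalar
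function $h(z)(g(z))$ is bounded and continuous on the strip and analytic inside,
and on the boundary its modulus is at most $\norm h$. Consequently
\begin{equation}\label{values}
\norm{Jf(\theta)}_{E_\theta}\le1\qquad\text{and}\qquad
|\phi(g(\theta))|\le\norm{\phi}_{F_\theta}\quad(\phi\in F_\theta).
\end{equation}
Now observe that for $x\in I_n$
$$f^0_x(\theta)=f_x(\theta)-ne^{-n\theta}\tilde f^+_x(\theta)
-ne^{-n(1-\theta)}\tilde f^-_x(\theta),$$
and likewise for $g^0_y(\theta)$. The moduli of the three coefficients add up to at
most $c_\theta:=1+1/\theta+1/(1-\theta)$. Since $I_n$ spans $X_n$ and $J_n$ spans
$Y_n'$, we obtain linear operators
\begin{align*}
R_n&:X_n\to E_\theta,& R_nx&:=Jf^0_x(\theta),\\
Q_n&:F_\theta\to Y_n,& \langle Q_n\phi,y\rangle&:=\phi(g^0_y(\theta))\quad(y\in Y_n').
\end{align*}
By \eqref{values} and the choice of the nets, both have norm at most $2c_\theta$.
Finally, for all $x\in X_n$ and $y\in Y_n'$,
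$$\langle Q_nR_nx,y\rangle=\beta(f^0_x(\theta),g^0_y(\theta))
=v_n(1)\,\langle u_nx,y\rangle.$$
As $v_n(1)\ge1/4$, the sequence $(u_n)$ factors uniformly through
$E_\theta\Id F_\theta$.
\end{proof}

\section{\sc Applications}
In the first two parts of this section $T$ denotes the embedding from
corollary~\ref{calderon}.

\subsection*{Weyl Numbers and Entropy Numbers}
For the real method the measure of non-compactness satisfies a logarithmically
convex interpolation inequality \cite{cfm}. The natural inequality for entropy
numbers fails for that method \cite{en}, but the entropy numbers of an
interpolated compact operator still tend to zero. For the complex method even
this is lost. We refer to \cite{pietsch} for the definitions.
\begin{cor}
Let $(s_k)$ denote the Weyl, Gelfand, Kolmogorov or entropy numbers. Then
$$\lim_ks_k(T_0)=\lim_ks_k(T_1)=0,\qquad\text{but}\qquad
\inf_ks_k(T_\theta)>0\quad\text{for all }0<\theta<1.$$
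\end{cor}
\begin{proof}
All four sequences tend to zero for compact operators. For the identity of
$\ell_2^n$ we have $\lim_ns_k=1$ for each fixed $k$. Now use the uniform
factorization and the ideal property of $s_k$.
\end{proof}
In particular, there is no general estimate
$s_{k(l)}(T_\theta)\le C\,s_l(T_0)^{1-\theta}s_l(T_1)^\theta$, however fast $k(l)$
grows, and even if $C$ may depend on the operator and the couples. The same
example rules out such an estimate for the measure of non-compactness.

\subsection*{Summing Norms}
For an operator $u:E\to F$ and $2\le r<\infty$, the $(r,2)$-summing norm computed
with $n$ vectors is
$$\pi_{r,2}^{(n)}(u):=\sup\Bigl\{\Bigl(\sum_{i=1}^n\norm{uR\mathbf e_i}^r\Bigr)^{1/r}
\,:\,\norm{R:\ell_2^n\to E}\le1\Bigr\}.$$
It is at most $n^{1/r}\norm u$. Interpolating the map
$R\mapsto(uR\mathbf e_i)_{i\le n}$, as in \cite{dm}, one obtains for every operator
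$u$ between two couples
\begin{equation}\label{summing}
\pi_{r,2}^{(n)}(u_\theta)\le d_\theta[E_0,E_1]\cdot
\pi_{r,2}^{(n)}(u_0)^{1-\theta}\,\pi_{r,2}^{(n)}(u_1)^\theta.
\end{equation}
Here $d_\theta[E_0,E_1]$ is the supremum over $m$ of the norms of the identities
from $\LL(\ell_2^m,E_\theta)$ to $[\LL(\ell_2^m,E_0),\LL(\ell_2^m,E_1)]_\theta$. So
if this constant is finite, growth of order $o(n^{1/r})$ passes to the interpolated
operator. The next result shows that an assumption of this kind is needed.
\begin{cor}
Let $2\le r<\infty$ and $0<\theta<1$. Then $\pi_{r,2}^{(n)}(T_j)=o(n^{1/r})$ for
$j=0,1$, whereas $\inf_nn^{-1/r}\pi_{r,2}^{(n)}(T_\theta)>0$. In particular,
\eqref{summing} fails for $T$ with any finite constant.
\end{cor}
\begin{proof}
The lower estimate follows from the factorization of the identity of $\ell_2^n$.
Since $T_j$ is compact, for each $\varepsilon>0$ there are
$x_1',\dots,x_N'\in E_j'$ with
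$\norm{T_jx}\le\varepsilon\norm x+\sum_l|\langle x,x_l'\rangle|$ for all $x\in E_j$.
Hence $\pi_{r,2}^{(n)}(T_j)\le\varepsilon n^{1/r}+\sum_l\norm{x_l'}$.
\end{proof}

\subsection*{Identities on Minkowski Spaces and Schatten Classes}
Finally, theorem~\ref{main} decides which of the identities occurring in the
Bennett--Carl inequalities can be found in an interpolated compact operator. We
write $\ui_p$ for the Schatten classes and $\ui_p^n$ for their versions on
$\ell_2^n$.
\begin{cor}
Let $1\le p\le q\le\infty$. Each of the sequences $(\ell_p^n\Id\ell_q^n)_n$ and
$(\ui_p^n\Id\ui_q^n)_n$ satisfies the equivalent conditions of theorem~\ref{main}
if and only if $(p,q)\ne(1,1)$ and $(p,q)\ne(\infty,\infty)$.
\end{cor}
\begin{proof}
Outside the two exceptional cases there is $1<s<\infty$ with $p\le s\le q$. The
sequences then factor contractively through the identity of $\ell_s$ and $\ui_s$,
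respectively. These spaces have the form $[\ell_2,\ell_t]_\theta$ and
$[\ui_2,\ui_t]_\theta$ for suitable $1<t<\infty$ and $0<\theta<1$ (see \cite{BL}
and \cite{pt}). By lemma~\ref{necessary} their identities are almost Hilbertian.
\par
In the exceptional cases the kernel of the $n$-th identity contains the Fourier
matrix $w_{kl}=e^{2\pi ikl/n}$, $1\le k,l\le n$, as a submatrix; for the Schatten
classes use diagonal operators. This matrix has norm $n^{1/2}$ on $\ell_2^n$. If
$|w_{kl}-(a_k\,|\,b_l)|\le1/2$ with $\norm{a_k},\norm{b_l}\le C$, then
$$\frac{n^2}2\le\Bigl|\sum_{k,l}\overline{w_{kl}}\,(a_k\,|\,b_l)\Bigr|\le C^2n^{3/2}.$$
So $C$ cannot be independent of $n$, and condition (2) fails.
\end{proof}

\end{document}
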